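\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\J}{\mathcal{R}}

\begin{document}
\title[Inhomogeneous expanding Ricci solitons]{Existence and stability of inhomogeneous Ricci solitons over three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Type-III Ricci flows that collapse along tori are modeled by expanding solitons which solve the harmonic-Einstein equations on the limit space. We solve these equations on every closed hyperbolic $3$-manifold, for every reductive action of its fundamental group on a Hadamard manifold of curvature at most $-1$. The solution is unique, negatively curved, and linearly stable. This classifies the five-dimensional models with a closed three-dimensional base; most of them are not homogeneous. We then prove that their collapsed compact quotients attract all nearby solutions of Ricci flow, with no symmetry assumption.
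\end{abstract}
\maketitle

\section{Introduction}

In \cite{GIK06}, Guenther, Isenberg, and Knopf prove that three homogeneous expanding Ricci solitons are linearly stable. They regard this as one step in a program for immortal solutions with $|\operatorname{Rm}|\leq C/t$, the Type-III solutions. The program asks for a list of the solitons that model such solutions, for a proof that these attract nearby solutions, symmetric or not, and for the consequences on their collapsing compact quotients.

Much is now known where the models are homogeneous. See \cite{Lott10, Bamler, Lott26} for dimension three, \cite{BL} for homogeneous flows, and \cite{JPW, WW} for stability. In higher dimensions, the models need not be homogeneous. Lott \cite{Lott07, Lott10} shows that blow-down limits of flows with local $\R^m$ symmetry over a closed base $B$ are governed by the \emph{harmonic-Einstein equations}
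\begin{equation}\label{HE}
\Rc(g)+g=\varphi^*h,\qquad \tau_g(\varphi)=0.
\end{equation}
Here $g$ is a metric on $B$, and $\varphi$ is a map from the universal cover $\tilde B$ to a nonpositively curved space $(X,h)$, equivariant for a representation $\rho$ of $\Gamma=\pi_1(B)$. Its tension field is $\tau_g(\varphi)$. Lafuente and Thompson \cite{LT} derive the same equations for nilpotent symmetry.

Listing these models therefore means solving (\ref{HE}). If $\dim B\leq1$, the models are locally homogeneous. If $\dim B=2$, they correspond to Higgs bundles \cite{LT}. If $\dim B\geq4$, the problem contains that of listing all closed negative Einstein manifolds. So dimension three is the last case in which one can hope for a full answer. As far as we know, the literature has no general existence or uniqueness theorem there for nonconstant $\varphi$. The stability theorems closest to ours concern invariant perturbations, with $\varphi$ constant or $B$ a circle \cite{Knopf09, Williams}.

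This note treats three-dimensional bases when $X$ has curvature at most $-1$. That hypothesis always holds for $m=2$, which is to say for five-dimensional flows. We obtain three results.
\begin{enumerate}
\item Apart from quotients of $\mathbb{H}^2\times\R$, equations (\ref{HE}) have a solution if and only if $B$ is hyperbolic and $\rho$ is reductive. The metric $g$ is unique and has negative sectional curvature. No smallness is required of $\rho$. (See Theorem~\ref{Exist}.)
\item The solution is linearly stable. Its only neutral modes come from the centralizer of $\rho$. (See Theorem~\ref{Stable}.)
\item Every $T^2$-bundle with reductive monodromy over a closed hyperbolic $3$-manifold carries a nonempty open set of metrics whose Ricci flows are Type III and converge to the corresponding soliton. No symmetry is imposed on these metrics. If the monodromy group is infinite, the soliton is not homogeneous. (See Corollary~\ref{Five} and Theorem~\ref{Attract}.)
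\end{enumerate}
The second result is the key to the other two. It rests on a sum-of-squares estimate, which starts from the identity of Koiso \cite{Koiso} that is applied to $\operatorname{sol}$ geometry in \cite{GIK06}. Existence and uniqueness then follow by the continuity method, with compactness supplied by hyperbolic Dehn surgery.

We do not settle the three-dimensional case for all targets. Monodromy of higher rank remains open, and our convergence theorem is local.

Section~\ref{Background} recalls how (\ref{HE}) produces solitons and estimates the curvature of its solutions. Section~\ref{Linear} linearizes the associated flow, and Section~\ref{Spectra} proves the spectral bound. Section~\ref{Existence} establishes existence and uniqueness. Section~\ref{Nonlinear} proves asymptotic stability, and Section~\ref{Open} lists some open questions.

\section{Motivation and background}\label{Background}

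Throughout, $B$ is a closed, connected, orientable $3$-manifold. We call it hyperbolic if it admits a metric of constant negative curvature.

\subsection{Solitons on flat bundles}\label{Flat}

Let $\mathcal{P}$ be the space of inner products $G$ on $\R^m$, with the metric $\frac14\tr(G^{-1}dG\,G^{-1}dG)$. It is a symmetric space of nonpositive curvature. Let $\rho:\Gamma\to\GL(m,\R)$ satisfy $|\det\rho|=1$, and let $\varphi=G:\tilde B\to\mathcal{P}$ be equivariant with constant determinant. Consider the metric
\begin{equation}\label{Soliton}
\hat g=g+G_{ab}\,dy^a\,dy^b\qquad\text{on }\tilde B\times\R^m.
\end{equation}
Its Ricci tensor is block diagonal, with horizontal part $\Rc(g)-\varphi^*h$ and vertical part $-\frac12\tau_g(G)$; see \cite[\S4]{Lott07}. Hence (\ref{HE}) is equivalent to the expanding soliton equation
\[
2\Rc(\hat g)+2\hat g+\Lie_Y\hat g=0,\qquad Y=-y^a\frac{\partial}{\partial y^a}.
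\]
The corresponding Ricci flow is $2tg+G$. If $\rho$ takes values in $\GL(m,\Z)$, this flow descends to a torus bundle over $B$. The quotient is a \emph{pseudosoliton} in the language of \cite{GIK06}.

\subsection{Equivariant harmonic maps}\label{Harmonic}

Let $(X,h)$ be a Hadamard manifold with
\begin{equation}\label{H}
\sec(h)\leq-1,
\end{equation}
a condition that is vacuous if $\dim X\leq1$. We call $\rho:\Gamma\to\operatorname{Isom}(X)$ \emph{reductive} if either
\begin{itemize}
\item[(i)] it fixes no point of the ideal boundary $\partial X$, or
\item[(ii)] it acts by translations, possibly trivial, along some geodesic.
\end{itemize}
Then every metric $g$ on $B$ admits an equivariant harmonic map $\varphi_g$, and this map minimizes energy. In case (i), see \cite{Corlette, Labourie}. In case (ii), we take $X$ to be the geodesic and use Hodge theory. Any two such maps are joined by a parallel geodesic homotopy \cite{Hartman}, so $T(g):=\varphi_g^*h$ depends only on $g$.

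Reductivity is also necessary. Suppose that $\varphi$ is harmonic and that $\rho$ fixes $\xi\in\partial X$, with Busemann function $b$. Then $d(b\circ\varphi)$ descends to $B$, and (\ref{H}) gives
\[
\Delta(b\circ\varphi)\geq|d\varphi|^2-|d(b\circ\varphi)|^2\geq0.
\]
Integration shows that $\varphi$ maps into one geodesic ending at $\xi$. So (ii) holds.

We regard $\varphi^*TX$ as a bundle over $B$. In an orthonormal frame, write
\[
\varphi_i=d\varphi(e_i),\quad S_{ij}=\nabla_i\varphi_j,\quad T=\varphi^*h,\quad e=\tr T,\quad w=1-e.
\]
For a section $\psi$ of $\varphi^*TX$, let $\omega=\langle\psi,d\varphi\rangle$. Define the symmetric endomorphism $\J$ by $\langle\J\psi,\psi\rangle=-\sum_i\sec(\psi,\varphi_i)|\psi\wedge\varphi_i|^2$. By (\ref{H}),
\begin{equation}\label{Jbound}
\langle\J\psi,\psi\rangle\geq e|\psi|^2-|\omega|^2\geq0.
\end{equation}
Let $\mathcal{U}$ be the space of sections $u$ with $\nabla u=0$ and $\J u=0$. If $0\neq u\in\mathcal{U}$, then every $\varphi_i$ is a multiple of $u$. The geodesic rays in the direction $u$ then share an endpoint, which $\rho$ fixes. So $\mathcal{U}=0$ in case (i).

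\subsection{Curvature of solutions}

The next estimate is a Schwarz lemma. (Compare \cite{DT} for surfaces.)

\begin{proposition}\label{Curv}
Let $(g,\varphi)$ solve (\ref{HE}), and assume (\ref{H}). Then $0\leq w\leq 1$,
\begin{equation}\label{Bochner}
-\tfrac12\Delta w\geq|S|^2-ew,
\end{equation}
and the plane with unit normal $\nu$ has sectional curvature
\begin{equation}\label{Sec}
K(\nu^\perp)=-\tfrac12w-T(\nu,\nu).
\end{equation}
Exactly one of the following holds.
\begin{itemize}
\item[(a)] $w>0$ everywhere.
\item[(b)] $w=0$, $S=0$, and $T=\frac13g$.
\item[(c)] $w=0$, $S=0$, and $(\tilde B,g)=\mathbb{H}^2\times\R$, with $T$ the metric of the factor $\R$.
\end{itemize}
In cases (a) and (b), one has $-1\leq K<0$.
\end{proposition}

\begin{proof}
Bochner's formula, (\ref{HE}), and (\ref{H}) give
\[
\tfrac12\Delta e\geq|S|^2+\langle T-g,T\rangle+(e^2-|T|^2)=|S|^2-ew,
\]
which is (\ref{Bochner}). At a maximum of $e$, it shows that $e\leq1$. In dimension three, $K(\nu^\perp)=\frac12R-\Rc(\nu,\nu)$. Since $R=e-3$, this is (\ref{Sec}), and the bounds on $K$ follow.

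Because $\Delta w\leq2w$, the strong maximum principle shows that $w>0$ or $w\equiv0$. In the second case, $S=0$, so $T$ is parallel with trace one. If $T\neq\frac13g$, then $\tilde B$ splits off a line. Along this line $\Rc=0$, hence $T=1$, and (c) follows.
\end{proof}

If $B$ is hyperbolic, then $\Gamma$ contains no copy of $\Z^2$, so (c) cannot occur.

\section{A modified Ricci flow and its linearization}\label{Linear}

\subsection{The flow}

Solutions of (\ref{HE}) are the fixed points of
\begin{equation}\label{Flow}
\partial_sg=-2(\Rc+g-T),\qquad\partial_s\varphi=\tau_g(\varphi).
\end{equation}
This is Ricci flow coupled to harmonic map flow \cite{Lott07, Muller}, after one divides the metric by $2t$ and puts $s=\frac12\log(2t)$.

\subsection{The linearization}

The computations of this subsection hold for any target. Fix a solution $(g,\varphi)$. A variation is a pair $(k,\psi)$, with $k$ a symmetric $2$-tensor and $\psi$ a section of $\varphi^*TX$. Its squared norm is $\int_B(|k|^2+4|\psi|^2)$. We identify vector fields with $1$-forms, write $k\cdot S=k^{ij}S_{ij}$, and denote the Lichnerowicz Laplacian by $\Delta_\ell$. Put
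\begin{gather*}
\beta(k)=\dv k-\tfrac12d\tr k,\qquad W(k,\psi)=\beta(k)-2\omega,\\
DV=(\Lie_Vg,\,d\varphi(V)).
\end{gather*}
The standard variation formulas are
\begin{align*}
\delta(-2\Rc)&=\Delta_\ell k-\Lie_{\beta(k)}g,\\
\delta T&=\Lie_\omega g-2\langle\psi,S\rangle,\\
\delta\tau&=\Delta\psi-\J\psi-k\cdot S-d\varphi(\beta(k)).
\end{align*}
Combining them gives the following.

\begin{proposition}\label{Lin}
The linearization of (\ref{Flow}) is $-L-DW$, where $L$ is the self-adjoint elliptic operator
\[
L(k,\psi)=\big(-\Delta_\ell k+2k+4\langle\psi,S\rangle,\;-\Delta\psi+\J\psi+2\,d\varphi(\omega)+k\cdot S\big).
\]
\end{proposition}

Thus $-L$ is the linearization in DeTurck gauge. Its low eigenvectors satisfy two constraints.

\begin{lemma}\label{Slice}
Let $P=-\Delta+1+T$, acting on vector fields. Then $WD=-P$ and $LD=DP$. If $L(k,\psi)=\mu(k,\psi)$ with $\mu<1$, then
\begin{equation}\label{Gauge}
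\dv k=2\omega,\qquad\tr k=0.
\end{equation}
\end{lemma}

\begin{proof}
One has $WDV=\Delta V+\Rc(V)-2T(V)=-PV$. By diffeomorphism invariance, $(L+DW)D=0$, so $LD=DP$. The adjoint of $D$ is $D^*(k,\psi)=-2(\dv k-2\omega)$, and $D^*L=PD^*$. Since $P\geq1$, an eigenvector with $\mu<1$ lies in the kernel of $D^*$. Finally, $\tr S=0$, so tracing the first component of $L$ gives $-\Delta\tr k+2\tr k=\mu\tr k$. Hence $\tr k=0$.
\end{proof}

\section{Spectral bounds}\label{Spectra}

For $u\in\mathcal{U}$, put $V_u=\langle u,d\varphi\rangle$.

\begin{theorem}\label{Stable}
Assume (\ref{H}), and let $(g,\varphi)$ solve (\ref{HE}) on a hyperbolic $B$. Then $L\geq0$, and every element of $\ker L$ has the form $(0,u)-DV_u$ with $u\in\mathcal{U}$. In particular, $L>0$ if $\rho$ fixes no point of $\partial X$.
\end{theorem}

\begin{proof}
The spectrum of $L$ is discrete. Let $(k,\psi)$ be an eigenvector with eigenvalue $\mu\leq0$, so that (\ref{Gauge}) holds. Then $Q:=\langle L(k,\psi),(k,\psi)\rangle_{L^2}\leq0$, and
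\[
Q=\int_B-\langle\Delta_\ell k,k\rangle+2|k|^2+8\langle\psi,k\cdot S\rangle+4|\nabla\psi|^2+4\langle\J\psi,\psi\rangle+8|\omega|^2.
\]

We first estimate the terms in $k$ alone. At a point, choose a frame in which $k$ is diagonal with entries $k_i$, and put
\[
\Theta=\sum_{i<j}K(e_i,e_j)(k_i-k_j)^2,\qquad F_{ijl}=\nabla_ik_{jl}-\nabla_jk_{il}.
\]
Then $\langle\Delta_\ell k,k\rangle=\langle\Delta k,k\rangle-2\Theta$. Koiso's identity \cite{Koiso} reads
\[
\int|\nabla k|^2=\int\tfrac12|F|^2+|\dv k|^2-\Theta.
\]
Because $\tr k=0$, one has $\sum_jF_{ijj}=-(\dv k)_i$. This sum has only two nonzero terms, so
\[
|\dv k|^2\leq2\sum_{i\neq j}F_{ijj}^2\leq|F|^2.
\]
Since $\dv k=2\omega$, we obtain
\[
\int-\langle\Delta_\ell k,k\rangle\geq\int6|\omega|^2+\Theta.
\]
Let $\zeta_i=k_{ij}\varphi_j$, so that $|\zeta|^2=\sum_lT_{ll}k_l^2$. If $\{i,j,l\}=\{1,2,3\}$, then $(k_i-k_j)^2=2|k|^2-3k_l^2$. So (\ref{Sec}) gives
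\[
\Theta=-\sum_l(\tfrac12w+T_{ll})(2|k|^2-3k_l^2)=-2|k|^2+\tfrac12w|k|^2+3|\zeta|^2.
\]
Therefore
\begin{equation}\label{Q1}
Q\geq\int14|\omega|^2+\tfrac12w|k|^2+3|\zeta|^2+8\langle\psi,k\cdot S\rangle+4|\nabla\psi|^2+4\langle\J\psi,\psi\rangle.
\end{equation}

Next we use the constraint again. Integrating $k^{ij}\nabla_i\omega_j$ by parts gives
\[
\int\langle\nabla\psi,\zeta\rangle+\langle\psi,k\cdot S\rangle+2|\omega|^2=0.
\]
Subtract six times this identity from (\ref{Q1}). The result is
\begin{equation}\label{Q2}
Q\geq\int3|\nabla\psi-\zeta|^2+|\nabla\psi|^2+2|\omega|^2+\tfrac12w|k|^2+2\langle\psi,k\cdot S\rangle+4\langle\J\psi,\psi\rangle.
\end{equation}

In case (b) of Proposition~\ref{Curv}, $S=0$, and each term in (\ref{Q2}) must vanish. Thus $\zeta=0$ and $\J\psi=0$. Since $d\varphi$ has rank three, $k=0$ and $\psi=0$. So $L>0$ in this case.

In case (a), we make Jacobi's substitution $\psi=wu$. Integration by parts and (\ref{Bochner}) give
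\begin{align*}
\int|\nabla\psi|^2&=\int w^2|\nabla u|^2-w\Delta w\,|u|^2\\
&\geq\int w^2|\nabla u|^2+2w|\langle u,S\rangle|^2-2e|\psi|^2.
\end{align*}
Insert this in (\ref{Q2}), and apply (\ref{Jbound}) to the combination $2|\omega|^2-2e|\psi|^2$. The terms containing $k$ and $S$ form a square, and we arrive at
\begin{equation}\label{Squares}
Q\geq\int3|\nabla\psi-\zeta|^2+w^2|\nabla u|^2+\tfrac12w\,\big|k+2\langle u,S\rangle\big|^2+2\langle\J\psi,\psi\rangle.
\end{equation}
Hence $\mu=0$, $u\in\mathcal{U}$, and $k=-2\langle u,S\rangle=-\Lie_{V_u}g$. Either $u=0$ or every $\varphi_i$ is a multiple of $u$. In both cases $d\varphi(V_u)=eu$, so $\psi=u-d\varphi(V_u)$.
\end{proof}

\section{Existence and uniqueness}\label{Existence}

We call two metrics on $B$ \emph{equivalent} if one is the pullback of the other by a diffeomorphism homotopic to the identity.

\begin{theorem}\label{Exist}
Assume (\ref{H}). If $B$ is hyperbolic and $\rho$ is reductive, then (\ref{HE}) has a solution. The metric $g$ is unique up to equivalence and satisfies $-1\leq K<0$. Conversely, if (\ref{HE}) has a solution, then $\rho$ is reductive, and either $B$ is hyperbolic or case (c) of Proposition~\ref{Curv} holds.
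\end{theorem}

The converse follows from Section~\ref{Harmonic}, Proposition~\ref{Curv}, and the fact that a closed negatively curved $3$-manifold is hyperbolic \cite{Perelman}. From now on, $B$ is hyperbolic.

\subsection{Short geodesics}

The curvature of a solution may be close to zero, so we cannot use compactness theorems for pinched curvature. We use two theorems of Thurston \cite{Thurston} instead.
\begin{itemize}
\item Let $\Omega$ be a compact, orientable, irreducible $3$-manifold with nonempty toral boundary. Suppose that $\Omega$ is not Seifert fibered and that every $\Z^2$ in $\pi_1(\Omega)$ is peripheral. Then the interior of $\Omega$ has a complete hyperbolic metric of finite volume.
\item Fill such a manifold along slopes whose lengths tend to infinity on every boundary torus. Then the filled manifolds are eventually hyperbolic, and contain closed geodesics whose lengths tend to zero.
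\end{itemize}
For constant curvature, the following lemma goes back to Kojima \cite{Kojima} and Sakai \cite{Sakai}.

\begin{lemma}\label{Drill}
Let $g$ be a negatively curved metric on $B$, and let $\mathcal{K}$ be a nonempty embedded link of closed geodesics. Then $B\setminus\mathcal{K}$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\begin{proof}
A sphere in $B\setminus\mathcal{K}$ bounds a ball in $B$, and a ball contains no closed geodesic. So $B\setminus\mathcal{K}$ is irreducible. It is not Seifert fibered, because it has a hyperbolic filling.

Let $H\cong\Z^2$ be a subgroup of $\pi_1(B\setminus\mathcal{K})$. Its image in $\Gamma$ lies in a maximal cyclic subgroup $\langle\gamma\rangle$. So $H\subset\pi_1(B_\gamma\setminus\mathcal{K}')$, where $B_\gamma=\tilde B/\langle\gamma\rangle$ and $\mathcal{K}'$ is the preimage of $\mathcal{K}$. Let $r$ be the distance from the closed geodesic in $B_\gamma$, which we call the core.

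Every component of $\mathcal{K}'$ other than the core is a geodesic line. The function $r$ is convex on such a line. It is also proper there, because distinct axes of $\Gamma$ have no common endpoint. Its minimum is unique, and is nondegenerate if positive.

For small $r_0$, the set $\{r\leq r_0\}\setminus\mathcal{K}'$ is homotopy equivalent to a torus if the core lies in $\mathcal{K}'$, and to a graph otherwise. As $r_0$ increases, passing a minimum adds a $1$-cell. Thus $\pi_1(B_\gamma\setminus\mathcal{K}')$ is either free or the free product of a free group with a peripheral $\Z^2$. By Kurosh's theorem, $H$ is peripheral.
\end{proof}

\begin{lemma}\label{Inj}
Metrics on $B$ with $-1\leq K<0$ and uniformly bounded volume have injectivity radius uniformly bounded below.
\end{lemma}

\begin{proof}
Suppose that $g_j$ is a sequence of counterexamples. Let $\varepsilon$ be a Margulis constant for $-1\leq K\leq0$. The set where $2\operatorname{inj}<\varepsilon$ is a disjoint union of tubes $U(\gamma)$, one about each primitive closed geodesic $\gamma$ of length less than $\varepsilon$ \cite[\S\S8--10]{BGS}. On $U(\gamma)$, let $r$ be the distance from $\gamma$ within the tube. There $2\operatorname{inj}$ equals the least displacement by a nontrivial power of $\gamma$. This increases strictly along rays normal to $\gamma$.

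If $\gamma$ is shorter than $\varepsilon/2$, then $\Sigma(\gamma)=U(\gamma)\cap\{\operatorname{inj}=\varepsilon/4\}$ is therefore a radial graph, and so is connected. Balls of radius $\varepsilon/8$ centered on $\Sigma(\gamma)$ lie in $U(\gamma)$ and have at least Euclidean volume. So the volume bound controls both the number of such $\gamma$ and the oscillation of $r$ on each $\Sigma(\gamma)$.

Pass to a subsequence along which the number of these geodesics is constant and their lengths converge. Let $\mathcal{K}_j$ consist of those whose lengths tend to zero. It is nonempty. For $\gamma\subset\mathcal{K}_j$, put $R_j(\gamma)=\min_{\Sigma(\gamma)}r-2$. Let $\Omega_j$ be the complement of the tubes $\{r<R_j(\gamma)\}$.

With bounded curvature, a lower bound for the injectivity radius at one point gives a lower bound at bounded distance \cite{CGT}. This has two consequences. First, $R_j(\gamma)\to\infty$. Second, the injectivity radius is bounded below on the $1$-neighborhood of $\Omega_j$. Since $\Omega_j$ is connected and has bounded volume, its diameter is bounded. Its boundary tori have collars of width one, on which $0\leq\nabla^2r\leq\coth r$. By Cheeger--Gromov compactness with boundary \cite{Kodani}, a subsequence of the $\Omega_j$ are uniformly bi-Lipschitz diffeomorphic to one compact manifold $\Omega$. By Lemma~\ref{Drill}, its interior is hyperbolic.

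A meridian on $\partial\Omega_j$ lifts to a loop in $\tilde B$ that links an axis and stays at distance $R_j(\gamma)$ from it. Its length is at least $2R_j(\gamma)$, for otherwise it would lie in a ball missing the axis. Thus $B$ is obtained from $\Omega$ by filling along slopes whose lengths all tend to infinity. So $B$ carries metrics of curvature $-1$ with arbitrarily short closed geodesics. This contradicts Mostow rigidity.
\end{proof}

\subsection{The continuity method}

Let $\rho$ be reductive. For $c\in[0,1]$, consider the equation
\begin{equation}\label{Path}
\Phi(c,g):=\Rc(g)+g-c\,T(g)=0.
\end{equation}
For $c>0$, this is (\ref{HE}) with target $(X,ch)$, which satisfies (\ref{H}). For $c=0$, it is (\ref{HE}) with target a point. So Proposition~\ref{Curv} and Theorem~\ref{Stable} apply for every $c$.

\begin{lemma}\label{Local}
Suppose that $\Phi(c_0,g_0)=0$. Then (\ref{Path}) has a smooth family of solutions $g_c$ through $g_0$, for $c$ near $c_0$ in $[0,1]$. Any solution $(c,g)$ sufficiently close to $(c_0,g_0)$ in $C^\infty$ has $g$ equivalent to $g_c$.
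\end{lemma}

\begin{proof}
The map $g\mapsto T(g)$ is smooth from $C^{3,\alpha}$ to $C^{3,\alpha}$. In case (i), this follows from the implicit function theorem, because the Jacobi operator $-\Delta+\J$ has kernel $\mathcal{U}=0$. In case (ii), $T(g)$ is the square of the harmonic $1$-form in a fixed cohomology class.

We use the Bianchi gauge, as in \cite{Biquard}. Put
\[
\hat\Phi(c,g)=\Phi(c,g)-\tfrac12\Lie_Zg,\qquad Z=\beta_{g_0}(g).
\]
Since $\varphi_g$ is harmonic, $\beta_g(\Phi(c,g))=0$ for all $g$. Also $\beta_g(\Lie_Zg)=\Delta Z+\Rc(Z)$, and $\Rc<0$ near $g_0$. Hence the zeros of $\hat\Phi$ near $g_0$ are exactly the solutions of (\ref{Path}) with $Z=0$. They are smooth by elliptic regularity. Because $\Delta+\Rc$ is invertible, every metric close to $g_0$ in $C^\infty$ is equivalent to a nearby one with $Z=0$.

The derivative of $\hat\Phi$ in $g$, from $C^{3,\alpha}$ to $C^{1,\alpha}$, is $-\frac12\Delta_\ell$ plus a compact operator. It remains to show that it is injective. If $k$ lies in its kernel, the linearized Bianchi identity gives $\beta(k)=0$ and $\delta\Phi(k)=0$. Let $\psi$ be the induced variation of $\varphi_g$; omit it if $c_0=0$. Then $(L+DW)(k,\psi)=0$. Since $WD=-P$ is invertible, we can add some $DV$ to make $W$ vanish, and the sum lies in $\ker L$. By Theorem~\ref{Stable}, $k=\Lie_{V'}g_0$ for some $V'$. Now $\beta(k)=0$ forces $V'=0$.
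\end{proof}

\begin{lemma}\label{Compact}
Any sequence of solutions $(c_j,g_j)$ of (\ref{Path}) with bounded volume subconverges smoothly, up to equivalence, to a solution.
\end{lemma}

\begin{proof}
By Proposition~\ref{Curv} and Lemma~\ref{Inj}, the curvature and diameter are bounded and the injectivity radius is bounded below. So a subsequence converges in $C^{1,\alpha}$ after pullback by diffeomorphisms. As $\operatorname{Out}(\Gamma)$ is finite, we may take these homotopic to the identity.

Comparison with a fixed equivariant map bounds the energy of $\varphi_j=\varphi_{g_j}$. Bochner's formula and Moser iteration then bound $|d\varphi_j|$. In case (i), the image of a fundamental domain stays bounded in $X$, since otherwise $\rho$ would fix a limit point in $\partial X$. In case (ii), we arrange this by translating $\varphi_j$. Elliptic estimates for $\varphi_j$ and $g_j$, applied alternately in harmonic coordinates, now bound all derivatives.
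\end{proof}

\begin{proof}[Proof of Theorem~\ref{Exist}]
A \emph{branch} is a family of equivalence classes of solutions, over an interval of $c$, that is locally given by Lemma~\ref{Local}. The set on which two branches agree is open by that lemma. It is closed because isometries subconverge, by the Arzel\`a--Ascoli theorem. So every solution lies on a unique maximal branch.

Solutions of (\ref{Path}) are critical points of
\[
\mathcal{A}(c,g)=\int_B\big(R+1-c\,|d\varphi_g|^2\big),
\]
and satisfy $\mathcal{A}=-2v$, where $v$ is the volume. Along a branch, therefore, $v'(c)=\frac12\int|d\varphi_g|^2$. Proposition~\ref{Curv} gives $c|d\varphi_g|^2\leq1$, so
\[
0\leq v'(c)\leq\frac{v(c)}{2c}\qquad(c>0).
\]
Hence the volume is bounded on each branch. By Lemmas~\ref{Compact} and \ref{Local}, every maximal branch is defined on all of $[0,1]$. So the equivalence classes of solutions at $c=1$ correspond bijectively to those at $c=0$. At $c=0$, there is exactly one, by Mostow rigidity.
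\end{proof}

\subsection{The solitons}

For $m=2$, the level set $\{\det G=1\}\subset\mathcal{P}$ is a hyperbolic plane of curvature $-2$. So Theorem~\ref{Exist} applies to every representation.

\begin{corollary}\label{Five}
Let $B$ be any closed orientable $3$-manifold, and let $\rho:\Gamma\to\GL(2,\R)$ satisfy $|\det\rho|=1$. Apart from $\mathbb{H}^2\times\operatorname{sol}^3$, a soliton of the form (\ref{Soliton}) exists if and only if $B$ is hyperbolic and $\rho$ is reductive. It is then unique up to isometry, and it is homogeneous only if $\varphi$ is constant.
\end{corollary}

\begin{proof}
Case (c) of Proposition~\ref{Curv} gives $\mathbb{H}^2\times\operatorname{sol}^3$. Given $g$, the harmonic metric $G$ is unique up to the centralizer of $\rho$ \cite{Corlette}. So only the last claim remains.

The Ricci tensor of $\hat g$ has eigenvalue $-1$ horizontally and $0$ vertically, so isometries of $\hat g$ descend to $(\tilde B,g)$. If they act transitively, then $(B,g)$ is closed, locally homogeneous, and negatively curved, hence of constant curvature. Then $T$ is a multiple of $g$. As $T$ has rank at most two, $T=0$.
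\end{proof}

Call $\rho:\Gamma\to\GL(m,\Z)$ \emph{admissible} if it preserves a complete totally geodesic submanifold $X\subset\{\det G=1\}$ satisfying (\ref{H}), and acts reductively on it.

\begin{example}
A representation into $\GL(2,\Z)$ is admissible unless its image is infinite and virtually unipotent. Inhomogeneous examples are plentiful: every hyperbolic $B$ has a finite cover whose fundamental group maps onto a free group of rank two \cite{Agol}, hence onto $\SL(2,\Z)$. For $m=4$, reductive representations into $\SL(2,\Z[i])$ are admissible, with $X$ of curvature $-1$. For any $m$, so are those whose image is generated by one semisimple matrix.
\end{example}

\section{Asymptotic stability of the compact quotients}\label{Nonlinear}

Let $\mathcal{M}\to B$ be a $T^m$-bundle with structure group $T^m\rtimes\GL(m,\Z)$ and admissible monodromy $\rho$. It need not be flat. For $m=2$, every smooth torus bundle has such a structure group \cite{EE}.

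Let $E\to B$ be the flat bundle of translation-invariant vertical vector fields, and fix an invariant $E$-valued connection form $\theta$ on $\mathcal{M}$. Let $(g,G)$ be the solution given by Theorem~\ref{Exist}, and let $\hat g$ be the soliton (\ref{Soliton}). The centralizer $\mathcal{C}$ of $\rho(\Gamma)$ in $\GL(m,\R)$ acts on $E$. For $C\in\mathcal{C}$, define a metric on $\mathcal{M}$ by
\[
\gamma_C=g+G(C\theta,C\theta).
\]
Write $|C|$ for the operator norm. Fix $\alpha\in(0,1)$, and let $\|\cdot\|$ denote the $C^{2,\alpha}$ norm with respect to the relevant $\gamma_C$, computed on unit balls of the universal cover.

\begin{theorem}\label{Attract}
There exist $\varepsilon,\nu>0$ with the following property. Suppose that $|C_0|<\varepsilon$ and that $\bar g_0$ is any smooth metric on $\mathcal{M}$ with $\|\bar g_0-\gamma_{C_0}\|<\varepsilon$. Then the Ricci flow $\bar g(t)$ with $\bar g(\frac12)=\bar g_0$ is immortal. There are diffeomorphisms $\Psi_t$ of $\mathcal{M}$ and elements $C_t\in\mathcal{C}$ such that
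\[
|C_t|=O(t^{-1/2}),\qquad\Big\|\frac1{2t}\Psi_t^*\bar g(t)-\gamma_{C_t}\Big\|=O(t^{-\nu}).
\]
In particular, the flow is Type III, and $(\mathcal{M},\bar g(t)/2t)$ converges to $(B,g)$ in the Gromov--Hausdorff sense. For any base points and any $t_j\to\infty$, the universal covers of $(\mathcal{M},\bar g(t_j)/2t_j)$ subconverge smoothly to the soliton $\hat g$.
\end{theorem}

We follow the flow over successive time intervals of a fixed length $\Lambda\geq1$, averaging over the fibers on each. Lott uses such a scheme for torus bundles over a circle \cite{Lott26}. Below, constants implied by $O(\cdot)$ and $O_\Lambda(\cdot)$ are independent of $C$. Only the latter depend on $\Lambda$.

\subsection{The linearized flow}

Put $\delta=|C|\leq1$. Locally $\theta=dy+A$, and in the coordinates $z=Cy$,
\[
\gamma_C=g+G(dz+CA,\,dz+CA).
\]
So on unit balls of the universal cover, $\gamma_C$ is within $O(\delta)$ of $\hat g$ in every $C^l$ norm. Thus Schauder estimates are uniform in $C$. The fibers of $\mathcal{M}$ have diameter $O(\delta)$.

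Let $\gamma(s)=\gamma_{e^{-s}C}$ for $0\leq s\leq\Lambda$. By Section~\ref{Flat}, $\gamma(s)$ solves the normalized Ricci flow $\partial_s\gamma=-2\Rc-2\gamma$ up to an error $O(\delta)$. In DeTurck gauge, the linearization about $\gamma(s)$ is
\begin{equation}\label{LinTotal}
\partial_s\kappa=\Delta_\ell\kappa-2\kappa.
\end{equation}
We describe a fiberwise invariant symmetric tensor by a triple $(k,a,\psi)$, through
\[
\kappa=k+2G(a,\theta_s)+G(\psi\theta_s,\theta_s),\qquad\theta_s=e^{-s}C\theta.
\]
Here $a$ is an $E$-valued $1$-form on $B$, and $\psi$ is a $G$-symmetric endomorphism of $E$, that is, a section of $\varphi^*T\mathcal{P}$. In this section, $L$ and $\mathcal{U}$ refer to the target $\mathcal{P}$.

\begin{lemma}\label{Reduce}
On invariant tensors, equation (\ref{LinTotal}) is
\begin{equation}\label{Reduced}
\partial_s(k,\psi)=-L(k,\psi),\qquad\partial_sa=-(d^*d+dd^*)a-a,
\end{equation}
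up to an operator of order at most two whose coefficients are $O(\delta)$. Moreover, $L\geq0$, and each element of $\ker L$ is $(0,u)-DV_u$ for some $u\in\mathcal{U}$. Every such $u$ is a parallel endomorphism of the flat bundle $E$.
\end{lemma}

\begin{proof}
The curvature of $C\theta$ is $O(\delta)$, so it is enough to compute for a flat connection. We use the reduced equations of \cite[\S4]{Lott10}; see also \cite[\S1]{Knopf09}. Up to terms quadratic in the perturbation, an invariant Ricci flow near the soliton solves
\[
\partial_tg=-2\Rc+2T,\qquad\partial_tG=\tau_g(G),\qquad\partial_tA=-d^*dA,
\]
plus the Lie derivative along $\frac12\nabla\log\det G$. This Lie derivative contributes $D(\frac12d\tr\psi)$ to the linearization.

The fibers have shape operators $\frac12G^{-1}\partial_iG$ and mean curvature zero. Hence the DeTurck field $\dv\kappa-\frac12d\tr\kappa$ has horizontal part
\[
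\beta(k)-\tfrac12\tr(\psi\,G^{-1}dG)-\tfrac12d\tr\psi=W(k,\psi)-\tfrac12d\tr\psi,
\]
and vertical part $-d^*a$. Add its Lie derivative and apply Proposition~\ref{Lin}. The terms in $W$ and $\tr\psi$ cancel, and we obtain (\ref{Reduced}). The term $-a$ comes from the factor $e^{-s}$ in $\theta_s$.

Since $X$ is totally geodesic, $L$ splits. On $k$ and the part of $\psi$ tangent to $X$, it is the operator of Theorem~\ref{Stable}. On the normal part of $\psi$, it is $-\Delta+\J$, which is nonnegative; an element $u$ of its kernel has $V_u=0$. This proves the claims about $L$.

Finally, $\nabla u=du+\frac12[G^{-1}dG,u]$, and $\langle\J u,u\rangle$ is a positive multiple of $|[G^{-1}dG,u]|^2$. So $du=0$ for $u\in\mathcal{U}$.
\end{proof}

\subsection{The nonlinear flow}

\begin{proof}[Proof of Theorem~\ref{Attract}]
Let $\bar g$ be a metric with $\eta:=\|\bar g-\gamma_C\|$, and suppose that $\eta+\delta$ is small in terms of $\Lambda$. Run the normalized Ricci--DeTurck flow from $\bar g$ with background $\gamma(s)$. By Schauder theory, its solution $\bar g(s)$ exists on $[0,\Lambda]$, and
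\begin{equation}\label{Approx}
\bar g(s)=\gamma(s)+\kappa(s)+O_\Lambda(\eta^2+\delta)\qquad\text{in }C^{2,\alpha},
\end{equation}
where $\kappa$ solves (\ref{LinTotal}) with $\kappa(0)=\bar g-\gamma_C$. Also $\|\kappa(s)\|=O_\Lambda(\eta)$.

Write $\kappa=\kappa^0+\kappa^\perp$, where $\kappa^0$ is the average of $\kappa$ over the local torus actions. These actions are isometric, so both summands solve (\ref{LinTotal}). In an invariant orthonormal frame, the components of $\kappa^\perp$ have mean zero on each fiber and have gradient $O_\Lambda(\eta)$. The fibers have diameter $O(\delta)$, so $|\kappa^\perp|=O_\Lambda(\delta\eta)$ on $[0,\Lambda]$. Interior estimates then give
\[
\|\kappa^\perp(\Lambda)\|=O_\Lambda(\delta\eta).
\]

System (\ref{Reduced}) is autonomous, self adjoint, and posed on the closed manifold $B$. Let $\mu>0$ be its smallest positive decay rate. Lemma~\ref{Reduce} provides $u\in\mathcal{U}$ with $|u|=O(\eta)$ and
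\[
\kappa^0(\Lambda)=(0,u)-DV_u+O(e^{-\mu\Lambda}\eta)+O_\Lambda(\delta\eta)\qquad\text{in }C^{2,\alpha}.
\]
We now remove the neutral part. Let $\Psi$ be the time-one flow of the horizontal lift of $V_u$, and put $C'=e^{u/2}e^{-\Lambda}C\in\mathcal{C}$. Then
\[
\Psi^*\gamma(\Lambda)=\gamma(\Lambda)+DV_u+O(\eta^2+\delta\eta),\qquad\gamma_{C'}=\gamma(\Lambda)+(0,u)+O(\eta^2).
\]
So $\eta':=\|\Psi^*\bar g(\Lambda)-\gamma_{C'}\|$ and $\delta':=|C'|$ satisfy
\[
\eta'\leq b_0e^{-\mu\Lambda}\eta+b_\Lambda(\eta^2+\delta),\qquad\delta'\leq e^{b_0\eta}e^{-\Lambda}\delta,
\]
where $b_0$ is independent of $\Lambda$ and $b_\Lambda\geq1$.

Fix $\Lambda\geq2$ with $b_0e^{-\mu\Lambda}\leq\frac14$. If $\eta$ is small enough, then $\eta'\leq\frac12\eta+b_\Lambda\delta$ and $\delta'\leq\frac14\delta$. Hence
\[
\eta'+4b_\Lambda\delta'\leq\tfrac12(\eta+4b_\Lambda\delta).
\]
For small $\varepsilon$, we can therefore repeat this step indefinitely, starting from $(\bar g_0,C_0)$. The resulting numbers $\eta_j$ and $\delta_j$ decay geometrically. Since $\sum\eta_j<\infty$, we even have $\delta_j=O(e^{-j\Lambda})$.

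Up to diffeomorphisms, the successive pieces form the normalized Ricci flow $\bar g(t)/2t$, with $2t=e^{2s}$. Estimate (\ref{Approx}) controls the intermediate times, and the two bounds in the theorem follow. The remaining claims follow from these bounds, the local form of $\gamma_C$, and Shi's derivative estimates.
\end{proof}

\section{Directions for further research}\label{Open}

For five-dimensional models over a closed three-dimensional base, the results above supply the list, the stability, and the behavior of the compact quotients that \cite{GIK06} asks for. Three questions remain.
\begin{enumerate}
\item Does (\ref{HE}) have a solution on every hyperbolic $B$ for every reductive $\rho$ into $\SL(m,\R)$? Our argument needs $e\leq1$, which can fail without (\ref{H}). For instance, the homothety onto a hyperbolic $3$-space of curvature $-\lambda$ gives a solution with $e=3/(1+2\lambda)$.
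\item What is the long-time behavior when the monodromy is not reductive?
\item Does every immortal $T^2$-invariant Ricci flow on the bundles of Section~\ref{Nonlinear} eventually enter the neighborhood of Theorem~\ref{Attract}?
\end{enumerate}

\end{document}
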